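# Every $p$-Divisible Group Appears in a Jacobian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be a principally quasi-polarized $p$-divisible group of dimension $d$ over an algebraically closed field of characteristic $p>0$. We show that in every genus $g>d(d+1)/2$ there is a smooth curve whose Jacobian has as its $p$-divisible group the direct sum of $D$ and an ordinary group. In particular, every $p$-divisible group is a direct factor of the $p$-divisible group of a Jacobian. The curve can be chosen so that its deformations induce all deformations of the local-local part of $D$. The least genus in which such curves exist for all $D$ is $d(d+1)/2$ or $d(d+1)/2+1$ if $p=2$, and it is asymptotic to $d^2/6$ if $p$ is odd.

**Résumé.** Soit $D$ un groupe $p$-divisible principalement quasi-polarisé de dimension $d$ sur un corps algébriquement clos de caractéristique $p>0$. Pour tout $g>d(d+1)/2$, il existe une courbe lisse de genre $g$ dont la jacobienne a pour groupe $p$-divisible la somme de $D$ et d'un groupe ordinaire. On peut exiger que ses déformations induisent toutes celles de la partie locale-locale de $D$. Le plus petit genre qui convient alors pour tout $D$ vaut $d(d+1)/2$ ou $d(d+1)/2+1$ si $p=2$, et il est équivalent à $d^2/6$ si $p$ est impair.

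## §1 Introduction

Fix an algebraically closed field $k$ of characteristic $p>0$. A *polarized group* will mean a principally quasi-polarized $p$-divisible group. Direct sums of polarized groups are orthogonal. If $Y$ is a $p$-divisible group with dual $Y^{\rm t}$, let $H(Y):=Y\oplus Y^{\rm t}$ with its hyperbolic polarization. Let $O:=H({\bf Q}_p/{\bf Z}_p)$, and let $E$ be the polarized group of a supersingular elliptic curve. Each polarized group $X$ over $k$ decomposes as $X^{\rm ll}\oplus O^f$, where $X^{\rm ll}$ is local-local and $f$ is the $p$-rank. Curves are smooth, projective, and connected unless they are called stable. Let $X(C)$ be the polarized group of the Jacobian of a curve $C$.

It is a long-standing problem to decide which groups $X(C)$ occur. The surveys [21] and [22] describe what is known for the coarser invariants. All $p$-ranks occur in all genera [7], whereas $E^g$ does not occur if $g>p(p-1)/2$ [6]. Thus one has to allow a complement, and one is led to the following question.

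**(\*)** *Is every $p$-divisible group over $k$ a direct factor of some $X(C)$? How large must the genus be?*

Two results come closest to an answer. Pries and Ulmer [23, Thm. 1.1] proved that every truncated Barsotti–Tate group of level $1$ is a direct factor of some $X(C)[p]$. Their curves are explicit and defined over ${\bf F}_p$, and their bound on the genus is exponential in the height. Their proof rests on the discrete classification in level $1$, while $p$-divisible groups have continuous moduli. Achter and Casalaina-Martin [1, Lemma 7.3] treated all levels, for principally polarized abelian varieties of dimension $d<p$. The restriction arises because they use an embedding into a Jacobian whose exponent is divisible by $(d-1)!$.

We answer (\*) for all $p$ and all dimensions. For polarized groups we obtain the simplest possible complement, namely an ordinary one.

**1.1. Definitions.** **(a)** A curve $C$ *realizes* a polarized group $D$ if $X(C)\cong D\oplus O^f$ for some $f\ge 0$.

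**(b)** Let ${\rm Nil}(C)\subseteq H^0(C,\omega_C)$ be the largest subspace on which the Cartier operator is nilpotent. It is the cotangent space of $X(C)^{\rm ll}$. We call $C$ *versal* if the multiplication map
$${\rm Sym}^2\,{\rm Nil}(C)\to H^0(C,\omega_C^{\otimes 2})$$
is injective. The deformations of a versal curve induce all deformations of $X(C)^{\rm ll}$ (see 5.2).

**1.2. Main Theorem A.** *Let $d\ge1$ and $g>d(d+1)/2$. Every polarized group of dimension $d$ over $k$ is realized by a versal curve of genus $g$ over $k$.*

**1.3. Corollary.** *Let $h\ge1$ and $g>h(h+1)/2$. Every $p$-divisible group of height $h$ over $k$ is a direct factor of $X(C)$ for some curve $C$ of genus $g$ over $k$. Every truncated Barsotti–Tate group of height $h$ and of any level $n$ over $k$ is a direct factor of $X(C)[p^n]$ for some such curve.*

**1.4. On the proof of Main Theorem A.** Join $m=d+1$ supersingular elliptic curves along a complete graph. To first order, smoothing the node between two components changes one off-diagonal coordinate of the deformation space of $E^m$. Hence the deformations of this stable curve induce all deformations of $E^m$. Over ${\bf C}$ the first order formula is due to Fay [9] and Yamada [27], and Codogni and Shepherd-Barron [4] used it to show that there are no stable Schottky forms. We prove the algebraic version we need in 2.5.2. The use of nodal curves to add ordinary factors is familiar from [7] and [21].

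This construction reaches only groups that specialize to $E^m$, and a supersingular polarized group specializes only to itself. We show in §3 that one ordinary factor removes this obstacle: $D\oplus O$ always specializes to $E^{d+1}$. In §4 we choose a direction of deformation in which all nodes are smoothed. The resulting curve is defined over a large extension of $k$. We return to $k$ by using that a polarized group is determined by a truncation of bounded level ([26], [18]).

**1.5. Complements and applications.** In §5 we deduce Corollary 1.3. We also show that at a versal curve, the central leaf, the Newton polygon stratum, and the Ekedahl–Oort stratum meet the moduli space of curves in the expected dimension. Finally, we check that the genus in 1.2 has to grow quadratically with $d$ even if versality is not required.

In §6 we determine the genus needed for versal realization. Let $\gamma(d)\ge2$ be the smallest integer such that every polarized group of dimension $d$ over $k$ is realized by a versal curve of each genus $g\ge\gamma(d)$. Counting dimensions in 1.1 (b) gives the necessary condition $d(d+1)/2\le 3g-3$. For odd $p$ this is asymptotically the only condition.

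**1.6. Main Theorem B.** **(a)** *If $p=2$, then $\frac{d(d+1)}2\le\gamma(d)\le\frac{d(d+1)}2+1$.*

**(b)** *There is an absolute constant $c$ such that for all odd $p$ and all $d\ge 1$ we have*
$$\frac{d(d+1)}6+1\le\gamma(d)\le\frac{d^2}6+c\,d^{5/3}.$$

If $D$ is supersingular of dimension $d$, the central leaf of $D\oplus O^{g-d}$ has codimension $d(d+1)/2$. So for odd $p$, all such leaves of codimension up to $(3-o(1))g$ contain Jacobians of smooth curves. We do not determine the full list of groups $X(C)$ in a fixed genus, and our curves are not explicit.

## §2 Preliminaries

Subsections 2.1 to 2.4 fix notations and state the results on $p$-divisible groups that we quote. In 2.5 we study the $p$-divisible group of a smoothing of a stable curve.

**2.1. Notations and conventions.** Let $K$ be an algebraic closure of $k((t))$, and let $R$ be the integral closure of $k[[t]]$ in $K$. It is a perfect valuation ring of rank $1$ with residue field $k$. An *arc* in a local $k$-scheme is a local $k$-morphism to it from ${\rm Spec}\,k[[t]]$.

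Dieudonné modules are contravariant. Over a perfect field and over $R$, the Dieudonné functor is an antiequivalence onto the category of finite free modules over the Witt ring equipped with operators $F$ and $V$. It is compatible with duality and base change [2]. A principal quasi-polarization corresponds to a perfect alternating form $\psi$ with $\psi(Fx,Fy)=p\,\sigma\psi(x,y)$. Teichmüller lifts are written $[a]$.

Let $\mathcal A_m$ and $\mathcal M_g$ be the moduli schemes over $k$ of principally polarized abelian varieties and of curves, with an auxiliary level structure prime to $p$.

**2.2. Leaves.** We use the following facts.

**(a)** For each $m$ there is an $n$ such that a polarized group of dimension $m$ over an algebraically closed field of characteristic $p$ is determined by its polarized $p^n$-torsion [26, 3.2.5]. For a polarized group $X$ of dimension $m$ over $k$, the points of $\mathcal A_m$ whose geometric polarized group is $X$ form a locally closed, regular, equidimensional subscheme $\mathcal A_m(X)$, the *central leaf* of $X$ ([18, §3], [26, 5.3.2]). Supersingular leaves are finite [18].

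**(b)** Every polarized group over $k$ or over $k[[t]]$ comes from a principally polarized abelian scheme [26, 5.3.3]. Two polarized groups over $k$ with the same Newton polygon are related by a quasi-isogeny that respects the polarizations [26, 5.3.3.1].

**(c)** Let $A$ be a principally polarized abelian scheme over an affine base of characteristic $p$. Let $\rho:A[p^\infty]\to\mathcal X$ be a quasi-isogeny of polarized groups that respects the polarizations. Then $\mathcal X$ is the polarized group of a principally polarized abelian scheme, namely $A/{\rm Ker}(p^n\rho)$ for $n\gg0$ (cf. [24, Ch. 6]).

We write $X\rightsquigarrow X'$ if the closure of $\mathcal A_m(X)$ meets $\mathcal A_m(X')$. By Serre–Tate theory and the flatness of completion, this holds if and only if $X$ is a geometric fibre of the universal deformation of $X'$. In that case the closure contains all of $\mathcal A_m(X')$. So the relation $\rightsquigarrow$ is transitive. It is also preserved by adding a fixed direct summand.

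**2.3. Minimal groups and Ekedahl–Oort strata.** For coprime integers $0\le a\le h$, let $M_{a,h}$ be the Dieudonné module of rank $h$ generated by elements $e_i$ ($i\in{\bf Z}$) with $e_{i+h}=pe_i$ and $Fe_i=e_{i+a}$. It has slope $a/h$. A $p$-divisible group is *minimal* if its Dieudonné module is a direct sum of such modules.

**(a)** A minimal group is determined by its $p$-torsion [19], and it has at most one principal quasi-polarization up to isomorphism [18, 3.7]. Thus the leaf of a minimal polarized group is an Ekedahl–Oort stratum.

**(b)** Let $Y$ and $Y'$ be minimal groups whose Newton polygons have the same end points, that of $Y'$ lying on or above that of $Y$. By Higuchi and Harashita [12], $Y'$ is a specialization of $Y$. Thus there is a $p$-divisible group over $k[[t]]$ with special fibre $Y'$ and geometric generic fibre $Y$. (To get the base $k[[t]]$, take an arc in the deformation space of $Y'$ whose generic point lies in the non-empty, locally closed locus defined by $Y$.)

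**(c)** The Ekedahl–Oort strata of $\mathcal A_m$ are indexed by elementary sequences $\nu$, which are certain non-decreasing functions on $\{0,\ldots,m\}$ with $\nu(0)=0$ [17]. The sequence $\nu=0$ belongs to $E^m$. Let $\bar M$ be the reduction mod $p$ of the Dieudonné module of a polarized group. If a subspace $P$ of dimension $i\le m$ is obtained from $\bar M$ by repeatedly applying $F$ and $V^{-1}$, then $\nu(i)=\dim F(P)$. (The polarization identifies the covariant and the contravariant modules up to a Frobenius twist.)

**(d)** If $\nu'\le\nu$ termwise, then the stratum of $\nu'$ lies in the closure of the stratum of $\nu$ [17, §11]. If $\nu(\lceil m/2\rceil)=0$, then all points of the stratum of $\nu$ are supersingular ([3, §4], [10]).

**2.4. Deformations of polarized groups.** Let ${\rm Def}(X)$ be the spectrum of the universal deformation ring, in characteristic $p$, of a polarized group $X$ over $k$. This is a power series ring. The Kodaira–Spencer map identifies its module of differentials with ${\rm Sym}^2\omega$, where $\omega$ is the module of invariant differentials of the universal group.

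Let $\mathcal X$ be a deformation of $X$ over a complete local noetherian ring with residue field $k$. Let $\mathcal X^{\rm mid}$ be the quotient of its connected part by its multiplicative part. It is a polarized deformation of $X^{\rm ll}$. If $f$ is the $p$-rank of $X$, then at every geometric point $\eta$ of characteristic $p$ we have
$$\mathcal X_\eta\cong\mathcal X^{\rm mid}_\eta\oplus O^f,\tag{1}$$
as both sides have the same dimension and the same polarized local-local part. The morphism ${\rm Def}(X)\to{\rm Def}(X^{\rm ll})$ induces the inclusion ${\rm Sym}^2\omega_{X^{\rm ll}}\subseteq{\rm Sym}^2\omega_X$ on cotangent spaces, so it is formally smooth.

For $X=E^m$ we use the coordinates $T_{ij}=T_{ji}$ of the universal display (cf. [16]). At a point with values in a perfect field, the Dieudonné module has a symplectic basis ${\bf x}_i,{\bf y}_i$ such that
$$F{\bf x}_j={\bf y}_j+\sum_i[T_{ij}]{\bf x}_i,\qquad F{\bf y}_j=-p{\bf x}_j.\tag{2}$$
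If $a_i$ spans the cotangent space of the $i$-th factor $E$, then $dT_{ij}$ is a non-zero multiple of $a_ia_j$ at the closed point.

**2.4.1. Lemma.** *If a polarized group over $k$ is realized by a versal curve of genus $g$ over an algebraically closed extension of $k$, then it is realized by a versal curve of genus $g$ over $k$.*

*Proof:* By 2.2 (a), the curves that realize the group form a reduced, locally closed subscheme of $\mathcal M_g$. The $p$-rank is constant on it, so the spaces ${\rm Nil}(C)$ form a subbundle of the Hodge bundle. Versality is therefore an open condition on this subscheme. A non-empty $k$-scheme of finite type has a $k$-point. $\square$

**2.5. Smoothings of stable curves.** Let $C_*$ be a stable curve of genus $g\ge2$ over $k$, possibly smooth. Let $C_i$ be the components of its normalization. Put $D_i:=X(C_i)^{\rm ll}$ and $D_*:=\bigoplus D_i$.

Let $\pi:\mathcal C\to S={\rm Spec}\,\Lambda$ be the universal deformation of $C_*$ in characteristic $p$. The completed local ring of $\mathcal C$ at a node $e$ is $\Lambda[[x,y]]/(xy-q_e)$, and the $q_e$ are part of a regular system of parameters of $\Lambda$. Let $\mathfrak q$ be the ideal they generate, and let $S_0:={\rm Spec}(\Lambda/\mathfrak q)$. Let $U\subseteq S$ be the open subscheme where all $q_e$ are invertible, i.e. over which $\pi$ is smooth.

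Let $\omega$ be the relative dualizing sheaf. Let $\mathcal I$ be the ideal of the singular locus of $\pi$; at a node it is $(x,y)$. We have $\Omega_{\mathcal C/S}=\mathcal I\omega$, and deformation theory gives
$$\Omega_S=\pi_*(\Omega_{\mathcal C/S}\otimes\omega)=\pi_*(\mathcal I\omega^{\otimes2}).\tag{3}$$
This is compatible with base change. Over $S_0$, the torsion section $xy\,(dx/x)^2$ supported at $e$ corresponds to a unit multiple of $dq_e$ (see [5, §1] and [11, §2]).

The group scheme $J:={\rm Pic}^0_{\mathcal C/S}$ is semi-abelian. We use the following properties of its Raynaud extension $J^\natural$ (see [8, Ch. II and III]). It has the same formal completion along the closed fibre as $J$. It is an extension of a principally polarized abelian scheme $B$ by a torus. Over $S_0$, the scheme $B$ is the product of the Jacobians of the components of the normalization. Over $U$, the group $J^\natural[p^\infty]$ is a subgroup of $J[p^\infty]$ with étale quotient, and the Weil pairing of $J$ restricts on it to the pull back of the Weil pairing of $B$.

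Let $\mathcal D:=B[p^\infty]^{\rm mid}$. It defines a morphism
$$\beta:S\to{\rm Def}(D_*),$$
and $\omega_{\mathcal D}$ is a direct summand of $\pi_*\omega$. The above properties have two consequences.

**(i)** For each geometric point $\eta$ of $U$, the curve $\mathcal C_\eta$ realizes $\mathcal D_\eta$, and ${\rm Nil}(\mathcal C_\eta)\subseteq\omega_{\mathcal D,\eta}$.

**(ii)** Under (3), the codifferential $d\beta:{\rm Sym}^2\omega_{\mathcal D}\to\Omega_S$ is multiplication of forms.

Indeed, over $U$ the polarized group $\mathcal D$ is obtained from $J[p^\infty]$ by removing an étale quotient and a multiplicative subgroup. This gives (i). The codifferential of the Torelli morphism is multiplication of forms [20]. So the functoriality of the Kodaira–Spencer map gives (ii) over $U$, and hence over $S$.

**2.5.1. Lemma.** *Suppose that $\beta$ is formally smooth. Then all geometric fibres of $\pi$ over $U$ are versal. Let $X$ be a polarized group over $k$. If some point of $\beta(U)$ has a generization in ${\rm Def}(D_*)$ with geometric fibre $X$, then $X$ is realized by a versal curve of genus $g$ over $k$.*

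*Proof:* The map $d\beta$ is a split injection, so the first assertion follows from (i) and (ii). As $\beta$ is flat, generizations lift along it. As $U$ is open, we get a point of $U$ at which the geometric fibre of $\mathcal D$ is $X$. Now apply (i) and 2.4.1. $\square$

**2.5.2. Lemma.** **(a)** *If all $C_i$ are versal, then the restriction $S_0\to\prod_i{\rm Def}(D_i)$ of $\beta$ is formally smooth.*

**(b)** *Let $i\ne j$. Let $a$ and $a'$ be sections of $\omega_{\mathcal D}$ whose restrictions over $S_0$ are supported on the $i$-th and on the $j$-th component, respectively. Then in $\Omega_S/\mathfrak q\Omega_S$ we have*
$$d\beta(aa')=\sum_e\varepsilon_e\,a(x_e)\,a'(y_e)\,dq_e.\tag{4}$$
*Here $e$ runs over the nodes that join the two components, and $a(x_e)$ and $a'(y_e)$ are the values of the two forms, in local coordinates, at the branches of $e$. The $\varepsilon_e$ are units of $\Lambda/\mathfrak q$ that do not depend on $a$ and $a'$.*

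*Proof:* The scheme $S_0$ is the product of the deformation spaces of the pointed curves $C_i$. The codifferential in (a) is the direct sum of the maps of 1.1 (b), followed by the inclusions into the spaces of quadratic differentials with at most simple poles at the marked points. This proves (a).

For (b), we compute the product $aa'$ modulo $\mathfrak q\mathcal I\omega^{\otimes2}$. By (ii) and (3), the squares of $a$ and $a'$ lie in $\mathcal I\omega^{\otimes2}$. As $\mathcal I$ is a radical ideal, $a$ and $a'$ lie in $\mathcal I\omega$. Away from the nodes that join the two components, one of the two forms lies locally in $\mathfrak q\omega$. So there the product is zero modulo $\mathfrak q\mathcal I\omega^{\otimes2}$.

At a node $e$ that joins the two components, we have $a\equiv x\,h(x)\,dx/x$ and $a'\equiv y\,h'(y)\,dx/x$ modulo $\mathfrak q\omega$, for some power series $h$ and $h'$. Both forms lie in $\mathcal I\omega$, and $xy\in\mathfrak q$. Therefore
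$$aa'\equiv h(0)h'(0)\,xy\,(dx/x)^2\pmod{\mathfrak q\mathcal I\omega^{\otimes 2}}.$$
As $h(0)=a(x_e)$ and $h'(0)=-a'(y_e)$, this is (4). $\square$

**2.5.3. Lemma.** *Suppose that the normalization of $C_*$ consists of one versal curve $C$ and possibly of some projective lines. For any elements $u_e\in k^\times$ there is an arc in $S$ on which $q_e=u_et$ and on which $\beta$ is constant. Its geometric generic fibre is a versal curve that realizes $X(C)^{\rm ll}$.*

*In particular, a polarized group that is realized by a versal curve of genus $g\ge2$ is realized by a versal curve of every larger genus.*

*Proof:* By 2.5.2 (a), the $q_e$ and the pull backs of coordinates on ${\rm Def}(D_*)$ are together part of a regular system of parameters of $\Lambda$. This gives the arc, and 2.5.1 applies. For the last assertion, obtain $C_*$ by identifying two points of $C$, use 2.4.1, and repeat. $\square$

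## §3 Specializations of polarized groups

This Section proves the following result. In 3.2 we reduce it to the case of a supersingular local-local part, which we then split in stages using 3.3.

**3.1. Theorem.** *Let $X$ be a polarized group over $k$ of dimension $m\ge2$ and of positive $p$-rank. Then the closure of $\mathcal A_m(X)$ contains every Ekedahl–Oort stratum whose sequence satisfies $\nu(m)\le1$ and $\nu(\lceil m/2\rceil-1)=0$. In particular, $X\rightsquigarrow E^m$.*

**3.2. Lemma.** *For every polarized group $D$ over $k$ there is a supersingular polarized group $D_0$ with $D\rightsquigarrow D_0$.*

*Proof:* Let $D_{\min}$ be the minimal polarized group with the same Newton polygon as $D$. By 2.3 (a) and (d), the closure of its leaf contains a superspecial point. So there is a principally polarized abelian scheme $A$ over $R$ such that $A_K[p^\infty]\cong D_{\min,K}$ and $A_k$ is supersingular.

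By 2.2 (b) and (c), some quotient of $A_K$ by a finite subgroup scheme has a principal polarization for which its polarized group is $D_K$. Divide $A$ by the schematic closure of that subgroup scheme. The principal polarization extends to the quotient, whose special fibre is supersingular. $\square$

For $r\ge0$, let $Y_r$ be the $p$-divisible group with Dieudonné module $M_{r,2r+1}$. Thus $H(Y_0)=O$.

**3.3. Key Lemma.** *Let $D$ be a supersingular polarized group of dimension $d\ge2$, and let $r\ge0$. There is a supersingular polarized group $D'$ of dimension $d-2$ such that*
$$D\oplus H(Y_r)\rightsquigarrow D'\oplus H(Y_{r+1}).$$

*Proof:* Let $(M,\psi)$ be the Dieudonné module of $D$. The proof has four steps.

**3.3.1. An isotropic submodule.** The solutions of $F^2x=px$ in $M[\frac1p]$ form a ${\bf Q}_p$-vector space of dimension $4d$. For such an $x$ we have
$$p\,\sigma\psi(x,Fx)=\psi(Fx,F^2x)=-p\,\psi(x,Fx).$$
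So $x\mapsto\psi(x,Fx)$ is a quadratic form with values in the ${\bf Q}_p$-line $\{z\mid\sigma z=-z\}$. As $4d\ge5$, it has a non-trivial zero $x$.

Let $N$ be the intersection of $M$ with the plane spanned by $x$ and $Fx$. It is an isotropic Dieudonné submodule, and it is a direct summand as a $W(k)$-module. It has rank $2$ and slope $1/2$, so $N\cong M_{1,2}$. Let $D'$ be the polarized group of $N^\perp/N$.

**3.3.2. A homomorphism that vanishes on the special fibre.** By 2.3 (b), there is a $p$-divisible group $\mathcal Y$ over $k[[t]]$ with special fibre $Y_{r+1}$ whose Dieudonné module $\mathcal N$ over $W(R)$ satisfies
$$\mathcal N_K:=\mathcal N\otimes W(K)\cong(N\oplus M_{r,2r+1})\otimes W(K).$$
We claim that the inclusion of $N$ into $\mathcal N_K$ lands in $\mathcal N$. The argument is the usual one for the part of highest slope (cf. [14]).

Let $\Theta:=p^{-1}V^2$. On $M_{a,h}$ it takes $e_i$ to $e_{i+h-2a}$, so it preserves $\mathcal N_K$. Hence $\Theta(\mathcal N)\subseteq p^{-1}\mathcal N\cap\mathcal N_K=\mathcal N$. The module $N$ has a basis fixed by $\Theta$. Let $z$ belong to this basis, and let $n\ge1$. For some integer $A>0$ we have $z\in[t^{-A}]\mathcal N+p^n\mathcal N_K$. As $\Theta$ is $\sigma^{-2}$-linear, for all $j\ge0$ we get
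$$z=\Theta^jz\in[t^{-A/p^{2j}}]\mathcal N+p^n\mathcal N_K.$$
Expand the coordinates of $z$, in a basis of $\mathcal N$, into Teichmüller series. Letting $j\to\infty$, we see that their first $n$ digits have non-negative valuation. As $n$ is arbitrary, $z\in\mathcal N$.

We obtain a homomorphism $\iota:N\otimes W(R)\to\mathcal N$ of Dieudonné modules. Its special fibre is zero, because $Y_{r+1}$ has no slope equal to $1/2$.

**3.3.3. A symplectic reduction.** Let $\mathcal N^\vee$ be the Dieudonné module of $\mathcal Y_R^{\rm t}$. Give $(M\otimes W(R))\oplus\mathcal N\oplus\mathcal N^\vee$ the form
$$\langle(z,x,\xi),(z',x',\xi')\rangle=\psi(z,z')+\xi'(x)-\xi(x').$$
Let $L:=\{(n,\iota(n),0)\mid n\in N\otimes W(R)\}$. It is isotropic, it is stable under $F$ and $V$, and it is a direct summand as a $W(R)$-module. So $L^\perp/L$ is the Dieudonné module of a polarized group $\mathcal X$ over $R$, and its formation commutes with base change.

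Over $k$ we have $\iota=0$. Therefore $\mathcal X_k\cong D'\oplus H(Y_{r+1})$.

Over $K$, the module of $H(Y_r)$ splits off. What remains is the reduction of $M\oplus N\oplus N^\vee$ along the diagonal copy of $N$. For $z\in M$ put $\xi_z:=-\psi(\cdot,z)|_N$. The map $z\mapsto(z,0,\xi_z)$ takes values in $L^\perp$ and respects $F$, $V$, and the forms. Each class in the reduction has exactly one representative with second component $0$, and this representative has the form $(z,0,\xi_z)$. Therefore $\mathcal X_K\cong(D\oplus H(Y_r))_K$.

**3.3.4. Algebraization.** Isocrystals over $k$ are semisimple, so $N^\perp[\frac1p]$ has an $F$-stable complement $N'$ in $M[\frac1p]$. We can assume that $N'$ is isotropic: replace it by the graph of the map $h:N'\to N[\frac1p]$ defined by $\psi(hx,y)=-\frac12\psi(x,y)$ for $x,y\in N'$. The orthogonal complement $P$ of $N[\frac1p]\oplus N'$ is the polarized isocrystal of $D'$.

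Extend scalars to $W(R)[\frac1p]$. For $\xi\in\mathcal N^\vee[\frac1p]$, define $n'(\xi)\in N'$ by requiring $\psi(n,n'(\xi))=-\xi(\iota(n))$ for all $n\in N$. The rule
$$(z,x,\xi)\mapsto(z+n'(\xi),x,\xi)$$
defines an $F$-equivariant map $P\oplus(\mathcal N\oplus\mathcal N^\vee)[\frac1p]\to(L^\perp/L)[\frac1p]$ that respects the forms. Both forms are perfect and the ranks agree, so it is an isomorphism.

Thus $\mathcal X$ is related to $(D'\oplus H(\mathcal Y))_R$ by a quasi-isogeny that respects the polarizations. By 2.2 (b) and (c), $\mathcal X$ comes from a morphism ${\rm Spec}\,R\to\mathcal A_{d+2r+1}$. By 3.3.3, this morphism gives the required specialization. $\square$

**3.4. Proof of 3.1.** Write $X=D\oplus O$. By 3.2 we have $X\rightsquigarrow D_0\oplus H(Y_0)$ with $D_0$ supersingular. Let $r:=\lfloor(m-1)/2\rfloor$. Applying 3.3 $r$ times, we get $X\rightsquigarrow X_1$, where $X_1$ is either $H(Y_r)$ or $E\oplus H(Y_r)$.

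The group $X_1$ is minimal, so its leaf is an Ekedahl–Oort stratum, with some sequence $\nu_1$. As $X_1$ is not supersingular, $\nu_1(\lceil m/2\rceil)\ge1$ by 2.3 (d). So every $\nu$ as in 3.1 satisfies $\nu\le\nu_1$, and 2.3 (d) ends the proof. $\square$

## §4 Proof of Main Theorem A

In 4.1 and 4.2 we construct an arc in ${\rm Def}(E^m)$ that lies in the strata of 3.1 and on which all coordinates $T_{ij}$ have order exactly $1$. In 4.3 we lift it to a smoothing of a stable curve. Equations like those of 4.1 occur in the study of supersingular abelian varieties ([15], [10]).

Let $m\ge2$ and $s:=\lceil m/2\rceil-1$. For a vector $v$, let $v^{[j]}$ be obtained by raising its coordinates to the power $p^j$. A dot denotes the standard bilinear form.

**4.1. Lemma.** *There is a vector $v\in k^m$ with all coordinates non-zero such that $v^{[1]},v^{[3]},\ldots,v^{[2s-1]}$ are linearly independent and orthogonal to $v$.*

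*Proof:* Let $Z(n,j)\subseteq{\bf A}^n$ be the cone defined by $v\cdot v^{[2i-1]}=0$ for $1\le i\le j$. Put $l:=\lceil n/2\rceil$. We first show that
$$\dim Z(n,j)\le n-j\quad\text{for }0\le j\le l.\tag{5}$$
The cone $Z(n,l)$ is cut out in $Z(n,j)$ by $l-j$ homogeneous equations, so it suffices to treat $j=l$.

For $v\in Z(n,l)$, the spaces $P:=\langle v,v^{[2]},\ldots,v^{[2l]}\rangle$ and $Q:=\langle v^{[1]},v^{[3]},\ldots,v^{[2l-1]}\rangle$ are orthogonal. If the listed generators of $P$ were independent, we would have $\dim P+\dim Q=2l+1>n$. So they are dependent. Hence $P=P^{[2]}$ and $Q=P^{[1]}$. Thus $P$ is defined over ${\bf F}_{p^2}$ and has dimension at most $\lfloor n/2\rfloor=n-l$. There are finitely many such subspaces, so (5) holds.

We have $\dim Z(m,s)\ge m-s$. By (5) with $n=m-1$, the intersection of $Z(m,s)$ with a coordinate hyperplane has smaller dimension. The vectors for which $v^{[1]},\ldots,v^{[2s-1]}$ are dependent lie in subspaces defined over ${\bf F}_{p^2}$ of dimension less than $s\le m-s$. So a general point of a component of $Z(m,s)$ works. $\square$

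**4.2. Lemma.** *Let $v$ be as in 4.1. Let $\tau$ be the arc in ${\rm Def}(E^m)$ given by $T_{ij}=t\,v_iv_j$. The sequence of its geometric generic fibre satisfies $\nu(m)=1$ and $\nu(s)=0$.*

*Proof:* Use the basis in (2) to write $\bar M=K^m\oplus K^m$. Put $\kappa(\zeta):=(T\zeta,\zeta)$, where $T\zeta=t(v\cdot\zeta)v$. From (2) we get
$$F(\xi,\zeta)=\kappa(\xi^{[1]}),\qquad V\big(\kappa(\zeta)+(\xi,0)\big)=(0,-\xi^{[-1]}).$$
Let $Q_j:=\langle v^{[1]},v^{[3]},\ldots,v^{[2j-1]}\rangle$. We have $F\bar M=\kappa(K^m)$ and $F^2\bar M=\kappa(Q_1)$. So $\nu(m)=1$.

For $1\le j\le s$ the matrix $T$ kills $Q_j$. Hence $\kappa(Q_j)=0\oplus Q_j$ is killed by $F$, and
$$F\big(V^{-1}\kappa(Q_j)\big)=F\big(\kappa(K^m)+(Q_j^{[1]}\oplus0)\big)=\kappa(Q_1+Q_j^{[2]})=\kappa(Q_{j+1}).$$
So for $s\ge1$ the subspace $\kappa(Q_s)$ is obtained from $\bar M$ by applying $F$ and $V^{-1}$. It has dimension $s$ and is killed by $F$. Thus $\nu(s)=0$. For $s=0$ this equality is trivial. $\square$

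**4.3. End of the proof of 1.2.** Let $D$ be a polarized group of dimension $d$, and let $m:=d+1$. Let $C_*$ be a stable curve made of $m$ supersingular elliptic curves, any two of which meet in exactly one node. Its genus is
$$m+\Big(\binom m2-m+1\Big)=\frac{d(d+1)}2+1.$$
We use the notations of 2.5, so that $D_*=E^m$. Write $q_{ij}$ for the parameters of the nodes.

By 2.5.2 (b), for $i<j$ the differential of $\beta^*T_{ij}$ at the closed point is a non-zero multiple of $dq_{ij}$. By 2.5.2 (a), the differentials of the $\beta^*T_{ii}$ are independent modulo the $dq_{ij}$. So $\beta$ is formally smooth, and $\tau$ lifts to an arc in $S$. On this arc, $q_{ij}$ is congruent mod $t^2$ to a non-zero multiple of $v_iv_jt$. As no $v_i$ vanishes, the generic point $\eta$ of the arc lies in $U$.

By 4.2 and 3.1, the image of $\beta(\eta)$ in $\mathcal A_m$ lies in the closure of $\mathcal A_m(D\oplus O)$. The morphism ${\rm Def}(E^m)\to\mathcal A_m$ is flat, so $\beta(\eta)$ has a generization with geometric fibre $D\oplus O$. By 2.5.1, some versal curve over $k$ of genus $d(d+1)/2+1$ realizes $D\oplus O$, and hence $D$. Lemma 2.5.3 gives all larger genera. $\square$

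## §5 Three complements

**5.1. Proof of 1.3.** If $Y$ has height $h$, then $H(Y)$ is a polarized group of dimension $h$. Apply 1.2 to it. The second assertion follows because every truncated Barsotti–Tate group over $k$ is a truncation of a $p$-divisible group [13, 4.4]. $\square$

**5.2. Proposition.** *Let $C$ be a versal curve of genus $g\ge2$ over $k$.*

**(a)** *Let $A$ be a complete local noetherian ring with residue field $k$, possibly of mixed characteristic. Every polarized deformation of $X(C)^{\rm ll}$ over $A$ is isomorphic to ${\rm Jac}(\mathcal C)[p^\infty]^{\rm mid}$ for some deformation $\mathcal C$ of $C$ over $A$.*

**(b)** *Let $Z\subseteq\mathcal A_g$ be the central leaf, the Newton polygon stratum, or the Ekedahl–Oort stratum through ${\rm Jac}(C)$. The codimension at $C$ of its inverse image in $\mathcal M_g$ equals the codimension of $Z$ in $\mathcal A_g$. The inverse image of the central leaf, with its reduced structure, is smooth at $C$.*

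*Proof:* The universal deformation rings of $C$ and of $X(C)^{\rm ll}$ over $W(k)$ are power series rings. By 2.5 (ii), the homomorphism between them is injective on relative cotangent spaces. So it is formally smooth. As formal deformations of curves are algebraizable, (a) follows.

By (1), the locus that $Z$ defines in ${\rm Def}(X(C))$ is the inverse image of the corresponding locus in ${\rm Def}(X(C)^{\rm ll})$. The deformation spaces of $C$ and of $X(C)$ are both formally smooth over ${\rm Def}(X(C)^{\rm ll})$. Together with the regularity of leaves, this gives (b). $\square$

In particular, let $g>d(d+1)/2$. Then each symmetric Newton polygon and each Ekedahl–Oort type of dimension $d$, completed by $g-d$ ordinary factors, defines a stratum of $\mathcal M_g$ that has a component of the expected dimension.

**5.3. Proposition.** *If every supersingular polarized group of dimension $d$ over $k$ is realized by a curve of genus $g\ge2$, versal or not, then $3g-3\ge\lfloor d^2/4\rfloor$.*

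*Proof:* The supersingular locus $\mathcal S_d\subseteq\mathcal A_d$ has dimension $\lfloor d^2/4\rfloor$ [15]. Let $\Gamma\subseteq\mathcal M_g\times\mathcal S_d$ be the set of pairs $(C,A)$ such that $C$ realizes $A[p^\infty]$. By 2.2 (a), it is the image of a scheme of finite type that parametrizes isomorphisms between polarized truncations. So it is constructible. It maps onto $\mathcal S_d$ by hypothesis. Its fibres over $\mathcal M_g$ are finite, as supersingular leaves are finite. Hence $\dim\mathcal S_d\le\dim\Gamma\le3g-3$. $\square$

## §6 Proof of Main Theorem B

In 4.3 each node controls one coordinate of ${\rm Def}(E^m)$, through its smoothing parameter. A node has two further parameters, the positions of its branches. For odd $p$ we will make nearly every node control three coordinates. The lower bounds are proved in 6.1. In 6.2 and 6.3 we give a gluing criterion, and in 6.4 and 6.5 we construct curves that satisfy it.

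**6.1. The lower bounds.** Let $C$ be a versal curve of genus $g\ge 2$ that realizes $E^d$. Comparing dimensions in 1.1 (b) gives $d(d+1)/2\le3g-3$. This is the lower bound of 1.6 (b).

Now let $p=2$. We use the observation that underlies the canonical theta characteristic (cf. [25]). The forms in ${\rm Nil}(C)$ are killed by the Cartier operator, so they are exact. Let $z$ be a separating function on $C$. Every rational function can be written $h_0^2+h^2z$, so every exact form can be written $h^2dz$. The product of two forms $h^2dz$ and $h'^2dz$ of ${\rm Nil}(C)$ is the square of $hh'dz$, which is therefore regular. The squares of regular forms make up a $k$-vector space of dimension $g$. Hence $d(d+1)/2\le g$. Together with 1.2, this proves 1.6 (a).

**6.2. Balanced configurations.** Let $C$ and $C'$ be curves. In local coordinates, evaluation of forms gives functions $f$ on $C$ and $f'$ on $C'$, with values in ${\rm Nil}(C)^\vee$ and ${\rm Nil}(C')^\vee$. We write $\dot f$ and $\dot f'$ for their derivatives.

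A *configuration of size $n$* on $(C,C')$ is a sequence $(x_l,y_l,u_l)_{1\le l\le n}$, where $x_l\in C$, $y_l\in C'$, and $u_l$ is a non-zero element of $T_{x_l}C\otimes T_{y_l}C'$. The configurations form a smooth variety of dimension $3n$. On it we have the map
$$\Phi:=\sum_lu_l\,f(x_l)\otimes f'(y_l)\in{\rm Nil}(C)^\vee\otimes{\rm Nil}(C')^\vee,$$
which does not depend on the coordinates. As in Terracini's lemma, the image of $d\Phi$ is spanned by the $3n$ tensors
$$f(x_l)\otimes f'(y_l),\qquad\dot f(x_l)\otimes f'(y_l),\qquad f(x_l)\otimes\dot f'(y_l).\tag{6}$$
We call a configuration *balanced* if at it $\Phi$ vanishes and $d\Phi$ is surjective.

**6.3. Proposition.** *Let $C_1,\ldots,C_N$ be versal curves of genus at least $2$. For each $i<j$, let a balanced configuration on $(C_i,C_j)$ be given. Suppose that on each $C_i$ all the chosen points are distinct. Let $C_*$ be the stable curve obtained by identifying $x_l$ with $y_l$ in all configurations. Then $\bigoplus X(C_i)^{\rm ll}$ is realized by a versal curve whose genus is that of $C_*$.*

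*Proof:* We use the notations of 2.5. Choose coordinates on ${\rm Def}(D_*)$ in blocks $T^{ij}$, $i\le j$, with the following properties. The blocks with $i<j$ cut out $\prod{\rm Def}(D_i)$, and on this product $T^{ii}$ restricts to a coordinate system of ${\rm Def}(D_i)$. For $i<j$, the block $T^{ij}$ takes values in ${\rm Nil}(C_i)^\vee\otimes{\rm Nil}(C_j)^\vee$, and the differential of $\langle T^{ij},a\otimes a'\rangle$ at the closed point is $aa'$.

As $C_i$ is versal, the restriction of $\beta^*T^{ii}$ to $S_0$ is part of a coordinate system on the deformation space of $C_i$. Complete it to such a system, and lift the added functions from $S_0$ to $S$. Let $S'\subseteq S$ be the zero scheme of all these lifts and of all $\beta^*T^{ii}$.

The scheme $S'$ is regular, with coordinates $q_e,x_e,y_e$. Over $S'\cap S_0$ the curves $C_i$ are constant, and $x_e$ and $y_e$ are the positions of the two branches of $e$. In particular, $\beta$ is constant on $S'\cap S_0$. So for $i<j$, formula (4) gives on $S'$
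$$\beta^*T^{ij}\equiv\sum_e\varepsilon_eq_e\,f_i(x_e)\otimes f_j(y_e)\pmod{\mathfrak q^2}.$$
Here $e$ runs over the nodes that join $C_i$ and $C_j$, and the $\varepsilon_e$ are invertible power series in the positions.

Let $S''$ be the spectrum of the completed local ring of the product of the $t$-line with the configuration spaces, at $t=0$ and at the given configurations. Map $S''$ to $S'$ by $q_e=t\,u_e/\varepsilon_e$. On $S''$ we get $\beta^*T^{ij}=t\Psi^{ij}$, where $\Psi^{ij}$ is congruent mod $t$ to the map $\Phi$ of the pair $(C_i,C_j)$. As the configurations are balanced, $t$ and the entries of all $\Psi^{ij}$ are part of a regular system of parameters on $S''$. So there is an arc in $S''$, with parameter $t$, on which all $\Psi^{ij}$ vanish.

Let $\eta$ be its geometric generic point. All $q_e$ are non-zero at $\eta$, and $\beta$ is constant on the arc. So $\mathcal C_\eta$ is smooth and realizes $D_*$.

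It remains to check versality. The differentials of the entries of the $\beta^*T^{ii}$ are independent at every point of $S$, and they pull back to zero on $S''$. For $i<j$, the differentials of the entries of the $\beta^*T^{ij}$ pull back at $\eta$ to the entries of $t\,d\Psi^{ij}$, which are independent. So $d\beta$ is injective at $\eta$, and $\mathcal C_\eta$ is versal by 2.5 (i) and (ii). We conclude by 2.4.1. $\square$

From now on, $b$ is a positive multiple of $6$ and $n:=b^2/3+b$.

**6.4. Lemma.** *There are vectors $v_l,\dot v_l,w_l,\dot w_l\in k^b$, for $1\le l\le n$, with the following two properties. First, $\sum v_l\otimes w_l=0$. Second, the tensors $v_l\otimes w_l$, $\dot v_l\otimes w_l$, $v_l\otimes\dot w_l$ span $k^b\otimes k^b$, even after any one of them is removed from the list.*

*Proof:* Partition the square $\{1,\ldots,b\}^2$ into triples of the shape $\{(i,j),(i',j),(i,j')\}$, and call $(i,j)$ the corner of such a triple. This is possible because the square is tiled by $2\times3$ rectangles, and such a rectangle is the union of $\{(1,1),(2,1),(1,2)\}$ and $\{(2,3),(1,3),(2,2)\}$.

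Let $e_1,\ldots,e_b$ be the standard basis of $k^b$. To each triple assign the quadruple $(v,\dot v,w,\dot w)=(e_i,e_{i'},e_j,e_{j'})$. The resulting $b^2$ tensors form the standard basis of $k^b\otimes k^b$. For each $j$ add the quadruple
$$\Big(-\sum_{i:\ (i,j)\text{ is a corner}}e_i,\quad e_1+\cdots+e_b,\quad e_j,\quad0\Big).$$
Now $\sum v_l\otimes w_l=0$. If a basis tensor $e_i\otimes e_j$ is removed, it can be recovered from $(e_1+\cdots+e_b)\otimes e_j$. $\square$

**6.5. Proposition.** *Let $p$ be odd. Over $K$ there is a versal curve $C'$ of genus*
$$g_1:=\frac{b(b+1)}2+1+4bn$$
*that realizes $E^b$ and has the following property. For each finite subset of $C'$, there is a balanced configuration of size $n$ on $(C',C')$ whose $2n$ points are distinct and avoid this subset.*

*Proof:* By 1.2 there is a versal curve $C$ over $k$ of genus $b(b+1)/2+1$ that realizes $E^b$. Fix a basis of ${\rm Nil}(C)$ and a coordinate on a dense open subset of $C$. Then $f$ takes values in $k^b$, and its values span $k^b$. We will attach a projective line to $C$ and smooth the union, so that the vectors of 6.4 appear on the line as jets of limits of forms.

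**6.5.1. Interpolation.** Fix distinct elements $\xi_1,\ldots,\xi_{2n}\in k$. We claim that for $1\le\alpha\le4bn+1$ there are distinct points $c_\alpha\in C$, distinct elements $z_\alpha\in k\setminus\{\xi_1,\ldots,\xi_{2n}\}$, and elements $\lambda_\alpha\in k^\times$, such that the function
$$\varphi(z):=\sum_\alpha\frac{\lambda_\alpha f(c_\alpha)}{(z-z_\alpha)^2}$$
has value and derivative $(v_l,\dot v_l)$ at $\xi_l$ and $(w_l,\dot w_l)$ at $\xi_{n+l}$, for all $l\le n$.

These jets belong to a vector space of dimension $4bn$. A pair $(c,\zeta)$ contributes the vector
$$f(c)\otimes\big((\xi_l-\zeta)^{-2},\,-2(\xi_l-\zeta)^{-3}\big)_{1\le l\le2n}.$$
As $p$ is odd, the $4n$ rational functions of $\zeta$ that appear here are linearly independent. So these vectors span the whole space. They are parametrized by an irreducible variety. Hence, among $4bn+1$ general ones, any $4bn$ form a basis. The unique linear relation between the $4bn+1$ vectors then has no zero coefficient. By adding a suitable multiple of this relation, we can write any vector as a linear combination with non-zero coefficients $\lambda_\alpha$. This proves the claim.

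**6.5.2. Limits of forms.** Attach a projective line $\Gamma$ with coordinate $z$ to $C$ by identifying $z_\alpha$ with $c_\alpha$. The resulting stable curve has genus $g_1$. At the node $\alpha$, choose $x$ and $y$ so that to first order they restrict to the fixed coordinate on $C$, centered at $c_\alpha$, and to $z-z_\alpha$. Let $\mathcal C$ be the curve over $k[[t]]$ given by 2.5.3 with $q_\alpha=-\lambda_\alpha t$. Then $C':=\mathcal C_K$ is versal and realizes $E^b$.

Lift the basis of ${\rm Nil}(C)$ to a basis of $\omega_{\mathcal D}$ over $k[[t]]$, and view it as a vector valued form $A$ on $\mathcal C$. Over $K$ its entries form a basis of ${\rm Nil}(C')$, so they are killed by the Cartier operator. The form $A$ vanishes on $\Gamma$. Thus $A/t$ is regular along $\Gamma$ outside the nodes. We claim that
$$(A/t)|_\Gamma=\varphi(z)\,dz.\tag{7}$$

At the node $\alpha$, write $A=(A_0+\sum_{j\ge1}A_jx^j+\sum_{j\ge1}B_jy^j)\,dx/x$, with coefficients in $k[[t]]^b$. The coefficients $A_0$ and $B_j$ are divisible by $t$, and $A_1\equiv f(c_\alpha)$ mod $t$. Substitute $x=-\lambda_\alpha t/y$ and $dx/x=-dy/y$. We find that $(A/t)|_\Gamma$ equals $\lambda_\alpha f(c_\alpha)\,dy/y^2$ plus a form with at most a simple pole.

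On the smooth locus of $\mathcal C$, the relative Cartier operator commutes with base change, and its target has no $t$-torsion. So it kills $A/t$, and hence the Cartier operator kills $(A/t)|_\Gamma$. Therefore this form has no residues. The two sides of (7) have the same polar parts on a projective line, so they are equal.

**6.5.3. Lifting the configuration.** Near each $\xi_l$, extend $z$ to a relative coordinate on $\mathcal C$. Use the entries of $A/t$ as the basis of ${\rm Nil}(C')$. Then the map $\Phi$ of the pair $(C',C')$ is given by power series over $k[[t]]$ in the variables $x_l-\xi_l$, $y_l-\xi_{n+l}$, and $u_l-1$. By (7) and 6.4, its reduction mod $t$ vanishes at the origin and has surjective differential there.

Hensel's lemma gives a zero of $\Phi$ that reduces to the origin. Its $2n$ points are distinct, because their reductions are. At this zero the tensors (6) span even after any one of them is removed, because this holds mod $t$.

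So the zero scheme of $\Phi$ over $K$ is smooth at this point, and each of the functions $x_l$ and $y_l$ has non-zero differential on it there. Thus all $x_l$ and $y_l$ are non-constant on the irreducible component through this point. A general point of that component is a balanced configuration whose points are distinct and avoid a given finite set. $\square$

**6.6. End of the proof of 1.6.** Let $p$ be odd, and let $D$ be a polarized group of dimension $d$ over $k$. Put
$$b:=6\lceil d^{1/3}\rceil,\qquad N:=\lceil(d+1)/b\rceil,\qquad m:=Nb.$$
Thus $d<m\le d+b$.

Take $N$ copies of the curve $C'$ of 6.5. For each pair of copies, choose in turn a balanced configuration of size $n$ that avoids all earlier points. Apply 6.3 over $K$, and then 2.4.1. We get a versal curve over $k$ that realizes $E^m$ and has genus
$$G=Ng_1+n\binom N2-N+1\le\frac{m^2}6+\frac{m^2}{2b}+\frac{m\,g_1}b.$$
As $g_1=O(b^3)$, we have $G\le d^2/6+c\,d^{5/3}$ for an absolute constant $c$.

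By 3.1 we have $D\oplus O^{m-d}\rightsquigarrow E^m$. Apply 2.5.1 to the universal deformation of the smooth curve just constructed, for which $U=S$. It shows that $D$ is realized by a versal curve of genus $G$ over $k$. By 2.5.3 the same holds in every genus $g\ge G$. Hence $\gamma(d)\le G$. $\square$
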